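\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\si}{\Sigma}
\newcommand{\hsi}{\widehat{\Sigma}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inj}{inj}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Eigenvalue maximization in large genus]{Eigenvalue maximization in large genus: limit shape and the number of boundary components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the minimal surfaces in spheres which maximize the normalized first Laplace eigenvalue become hyperbolic as the genus grows. Around most points their metrics converge smoothly to the plane of curvature $-8$, and the dimension of the ambient sphere tends to infinity. This confirms a suggestion of Karpukhin. We also show that the supremum of the normalized first Steklov eigenvalue in genus $\gamma$ with $\ell$ boundary components is $\gamma F(\ell/\gamma)+o(\gamma)$, uniformly in $\ell$, for a continuous function $F$ with values in $(0,\pi)$. It is asymptotic to the Laplace supremum exactly when $\ell/\gamma\to\infty$. Both results rest on a stability inequality whose constants do not depend on the surface.
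\end{abstract}

\maketitle

\section{Introduction}

All surfaces in this paper are connected and orientable. For a metric $g$ on the closed surface $M_\gamma$ of genus $\gamma$, write $\lambda_1(g)$ for the first positive eigenvalue of the Laplacian and $|M_\gamma|_g$ for the area, and set
$$\lambda_1^*(\gamma)=\sup_g\lambda_1(g)|M_\gamma|_g.$$
This number is finite by the theorems of Hersch \cite{He} and Yang-Yau \cite{YY}. Petrides \cite{Pe} proved that it is attained in every genus, by a metric with at most finitely many conical singularities; see also Karpukhin-Petrides-Stern \cite{KPS}. As discovered by Nadirashvili \cite{N}, a maximizer scaled so that $\lambda_1=2$ is induced by a branched minimal immersion into a unit sphere.

These minimal surfaces have been identified only for $\gamma\le2$. In large genus, attention has focused on their area. The Yang-Yau inequality gives $\limsup\lambda_1^*(\gamma)/\gamma\le4\pi$. Karpukhin-Vinokurov \cite{KV} lowered the constant, and Ros \cite{R} brought it to $4(3-\sqrt5)\pi$. The hyperbolic surfaces of Hide-Magee \cite{HM} show that it cannot be less than $\pi$. Using random unitary representations, Song \cite{So} constructed branched minimal surfaces in spheres whose curvature is close to $-8$ on average. In the same paper he records a suggestion of Karpukhin: the maximizers of $\lambda_1^*(\gamma)$ may also become almost hyperbolic as $\gamma\to\infty$.

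For a compact surface $\si$ of genus $\gamma$ with $\ell\ge1$ boundary components, Fraser-Schoen \cite{FS1,FS2} studied
$$\sigma_1^*(\gamma,\ell)=\sup_g\sigma_1(g)|\pa\si|_g,$$
where $\sigma_1$ is the first positive Steklov eigenvalue. Maximizers give free boundary minimal surfaces of area $\frac12\sigma_1^*(\gamma,\ell)$ in Euclidean unit balls. One has $\sigma_1^*(\gamma,\ell)\le2\pi(\gamma+\ell)$ by \cite{FS1}, and Colbois-Girouard-Raveendran \cite{CGR} showed that linear growth in the genus does occur with connected boundary. For fixed $\gamma$, Girouard-Lagac\'e \cite{GL} and Karpukhin-Stern \cite{KS} showed that $\sigma_1^*(\gamma,\ell)\to\lambda_1^*(\gamma)$ as $\ell\to\infty$. These results do not say whether $\sigma_1^*(\gamma,\ell)/\gamma$ converges as $\gamma\to\infty$, or how many boundary components are needed to approach the Laplace value.

We answer both questions and confirm Karpukhin's suggestion. We first fix some notation. Let $(\si,g)$ be a compact surface of genus $\gamma\ge2$ with $\ell\ge0$ boundary components. It is conformal to a closed hyperbolic surface $(M,h)$ with $\ell$ disjoint geodesic disks removed (see Section \ref{sec:measure}). Put $A=|M|_h=4\pi(\gamma-1)$, and let $\inj(p)$ be the injectivity radius of $h$ at $p$. If $\ell=0$, let $\mu_g$ be the area measure of $g$, and call $\lambda_1(g)$ the \emph{first eigenvalue}. If $\ell\ge1$, let $\mu_g$ be the length measure of $\pa\si$, and call $\sigma_1(g)$ the first eigenvalue. Finally, let $\|\cdot\|_{H^{-1}}$ be the norm dual to $\|\eta\|_{H^1}^2=\int_M(|d\eta|^2+\eta^2)\,dA_h$.

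\begin{thmA}
There are universal constants $c,C,\gamma_0>0$ with the following property. If $\gamma\ge\gamma_0$, the first eigenvalue of $(\si,g)$ is $\frac14$, and $\mu_g(\si)\ge A/2$, then
$$\mu_g(\si)+c\left(\|\mu_g-dA_h\|_{H^{-1}}^2+\int_Me^{-2\inj}\,dA_h+|M\setminus\si|_h\right)\le\left(1+\frac{C}{\log^2\gamma}\right)A.$$
\end{thmA}

Since there are hyperbolic surfaces with $\lambda_1\ge\frac14-o(1)$, the leading term is sharp, and $\lambda_1^*(\gamma)=\pi\gamma+o(\gamma)$. Our concern is with the three remainder terms. They show that a nearly maximal metric is close to the hyperbolic one in a weak sense, that few points lie on short loops, and that the holes have small total area. For exact maximizers the weak convergence improves to smooth convergence.

\begin{thmB}
For each $\gamma\ge2$, let $\Phi_\gamma:M_\gamma\to\Sp^{n_\gamma}$ be a branched minimal immersion by first eigenfunctions whose induced metric $g_\gamma$ realizes $\lambda_1^*(\gamma)$. Write $8g_\gamma=\rho_\gamma h_\gamma$, with $h_\gamma$ hyperbolic. Then, as $\gamma\to\infty$:
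\begin{itemize}
\item[(i)] For all $r,\eps>0$ and $k\in\mathbb N$, the points $p$ with
$$\inj(p)>r\quad\text{and}\quad\|\rho_\gamma-1\|_{C^k(B_r(p))}<\eps$$
fill a proportion of $M_\gamma$ which tends to $1$, for the area of $h_\gamma$ and for that of $g_\gamma$.
\item[(ii)] The Gauss curvature $K_\gamma$ of $g_\gamma$ satisfies
$$\frac1{|M_\gamma|_{g_\gamma}}\int_{M_\gamma}|K_\gamma+8|\,dA_{g_\gamma}\to0,$$
and the total branching order of $\Phi_\gamma$ is $o(\gamma)$.
\item[(iii)] $n_\gamma\to\infty$. In particular, the multiplicity of $\lambda_1(g_\gamma)$ tends to infinity.
\end{itemize}
\end{thmB}

In (i), balls and norms are those of $h_\gamma$. The statement says that $(M_\gamma,g_\gamma)$ converges smoothly, in the sense of Benjamini-Schramm, to the plane of curvature $-8$.

Our last result describes the Steklov problem in large genus, for any number of boundary components.

\begin{thmC}
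There is a continuous nondecreasing function $F:[0,\infty)\to(0,\pi)$ such that
$$\lim_{\gamma\to\infty}\ \sup_{\ell\ge1}\left|\frac{\sigma_1^*(\gamma,\ell)}{\gamma}-F\Big(\frac\ell\gamma\Big)\right|=0.$$
Moreover, there are constants $c,C>0$ such that, for all $\beta\ge0$,
$$c\,\frac{\log(2+\beta)}{1+\beta}\le\pi-F(\beta)\le C\,\frac{\log(2+\beta)}{1+\beta}.$$
\end{thmC}

Thus, for fixed $\ell$, the quotient $\sigma_1^*(\gamma,\ell)/\gamma$ has a limit, which does not depend on $\ell$ and is strictly less than $\pi$. The bound in \cite{FS1} gives $2\pi$. Also, along a sequence with $\gamma\to\infty$, we have $\sigma_1^*(\gamma,\ell)/\lambda_1^*(\gamma)\to1$ if, and only if, $\ell/\gamma\to\infty$. We do not obtain a closed formula for $F$.

The proof of Theorem A resembles an argument of Lima-Menezes \cite[Theorem A]{LM}. They test an eigenvalue problem with a map into a spherical cap. Such a map cannot be balanced, and they charge its unbalanced coordinate to the bottom eigenvalue. When equality holds, the coordinates are eigenfunctions, and the relation $\sum u_i^2=1$ determines the conformal factor. We use a map into a hemisphere of the unit sphere of $L^2(M)$. Its unbalanced part turns out to be negligible in large genus, and we replace the equality case by an estimate.

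Several ingredients have known sources. Maps of this kind into $L^2$ were introduced by Besson-Courtois-Gallot \cite{BCG}, and they are central in \cite{So}. Deriving $H^{-1}$ stability from the Cauchy-Schwarz inequality for the eigenvalue form is a method of Karpukhin-Nahon-Polterovich-Stern \cite{KNPS}, who work on a fixed surface. The term with the injectivity radius is a counterpart of the theorem of Ab\'ert-Glasner-Vir\'ag \cite{AGV} that Ramanujan graphs have few short cycles. Uniformization by round holes and the rate $\log\ell/\ell$ appear, for fixed genus, in \cite{KS}. Spectral gaps of coverings were first deduced from strong convergence of representations in \cite{HM}; we use the strong convergence theorem of Magee-Puder-van Handel \cite{MPH}.

The paper is organized as follows. Section \ref{sec:measure} treats the eigenvalue problem of a measure and shows that a measure with a spectral gap cannot concentrate. In Section \ref{sec:map} we construct the test map, and in Section \ref{sec:bounds} we prove Theorem A. Section \ref{sec:covers} is about coverings. Theorems B and C are proved in Sections \ref{sec:shape} and \ref{sec:steklov}.

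\section{The eigenvalue problem of a measure}\label{sec:measure}

Throughout, $c$ and $C$ are positive universal constants which may change from line to line. A constant which depends on a fixed surface is written $C'$.

Let $\si$ be a compact surface with a conformal structure, and let $\mu$ be a measure on $\si$ without atoms, of mass $m\in(0,\infty)$. We denote by $\lambda_1(\si,\mu)$ the largest $\lambda$ such that
\begin{equation}\label{eq:Q}
Q(u):=\int_\si|du|^2\,dA-\lambda\int u^2\,d\mu+\frac\lambda m\Big(\int u\,d\mu\Big)^2\ge0
\end{equation}
for all Lipschitz functions $u$. From now on $Q$ is taken with $\lambda=\lambda_1(\si,\mu)$. For $\mu=\mu_g$, this number is the first eigenvalue of $(\si,g)$. The last two terms of \eqref{eq:Q} add up to $-\lambda\min_{t\in\R}\int(u-t)^2d\mu$. Hence $\lambda_1(\si,\mu)$ does not decrease when $\mu$ is made smaller or $\si$ is made larger. This gives the following well-known fact.

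\begin{lemma}\label{lem:mono}
If $\ell,\ell'\ge1$, $\gamma'\ge\gamma$ and $\gamma'+\ell'\ge\gamma+\ell$, then $\sigma_1^*(\gamma',\ell')\ge\sigma_1^*(\gamma,\ell)$.
\end{lemma}

\begin{proof}
Attach a band to $(\si,g)$ along two short boundary arcs, and extend the metric to the new surface $\si'$. Let $\mu'$ be the restriction of $\mu_g$ to $\pa\si\cap\pa\si'$. Then $\lambda_1(\si',\mu')\ge\sigma_1(g)$, and the loss of mass is as small as we wish. Approximate the density of $\mu'$ in $L^2(\pa\si')$ by smooth positive densities, which are length measures of conformal metrics. Since the trace $H^1(\si')\to L^4(\pa\si')$ is bounded, the eigenvalues converge. So $\sigma_1^*$ does not decrease under the move $(\gamma,\ell)\mapsto(\gamma,\ell+1)$, nor, for $\ell\ge2$, under $(\gamma,\ell)\mapsto(\gamma+1,\ell-1)$. Repeating the first move and then the second gives the lemma.
\end{proof}

We use the following form of uniformization.

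\begin{theorem}[Haas \cite{Ha}, He-Schramm \cite{HS}]
A compact Riemannian surface of genus $\gamma\ge2$ with $\ell$ boundary components is conformal to the complement, in a closed hyperbolic surface of genus $\gamma$, of the interiors of $\ell$ disjoint embedded closed geodesic disks.
\end{theorem}

Accordingly, from now on $\si\subset M=\Gamma\backslash\Hy$, where $\Hy$ is the hyperbolic plane. Distances, balls and the area element $dA$ are hyperbolic unless another metric is indicated.

\begin{lemma}\label{lem:noconc}
For all $p\in M$ and $r\ge1$, we have $\lambda_1(\si,\mu)\,\mu(B_r(p))\le Ce^r$.
\end{lemma}

\begin{proof}
Every ball $B=B_{2/5}(q)$ is conformal to an open subset of $\Sp^2$. This is clear if $\inj(q)\ge\frac25$. Otherwise $\inj<\frac45<\operatorname{arcsinh}1$ on $B$, so $B$ lies in the collar of a closed geodesic \cite[Theorem 4.1.6]{Bu}, which is an annulus.

Let $0\le\chi\le1$ be a cutoff with compact support in $B$, equal to $1$ on $B_{1/5}(q)$, with $|d\chi|\le10$. If $\chi\mu\ne0$, Hersch's lemma \cite{He} gives an injective conformal map $u:B\to\Sp^2$ with $\int\chi u\,d\mu=0$. Applying \eqref{eq:Q} to the coordinates of $\chi u$, we get
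$$\lambda_1(\si,\mu)\,\mu(B_{1/5}(q))\le\int_B\big(|d\chi|^2+\chi^2|du|^2\big)\,dA\le C+8\pi.$$
A ball of radius $r$ in $\Hy$, and hence in $M$, is covered by $Ce^r$ balls of radius $\frac15$.
\end{proof}

By a \emph{local map of radius $r$} we mean a family $W=(w_y)_{y\in Y}$ of uniformly Lipschitz functions on $\si$, indexed measurably by a measure space $(Y,dy)$, with the following properties. Each $w_y$ is supported in a ball of radius $r$, the function $|dW|^2:=\int_Y|dw_y|^2dy$ is integrable, and
$$|W|^2:=\int_Yw_y^2\,dy\le1.$$
We write $Q(W)=\int_YQ(w_y)\,dy$, and similarly for the associated bilinear form. A local map need not be balanced, but its mean is small.

\begin{lemma}\label{lem:mean}
Let $W$ be a local map of radius $r\ge1$, and let $\lambda=\lambda_1(\si,\mu)$. For every continuous function $\eta$,
\begin{equation}\label{eq:mean}
\frac\lambda m\int_Y\Big(\int\eta w_y\,d\mu\Big)^2dy\le\frac{Ce^r}m\int\eta^2\,d\mu.
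\end{equation}
In particular,
\begin{equation}\label{eq:hersch}
0\le Q(W)\le\int_\si|dW|^2\,dA-\lambda\int|W|^2\,d\mu+Ce^r.
\end{equation}
\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality and Lemma \ref{lem:noconc}, $\lambda(\int\eta w_y\,d\mu)^2\le Ce^r\int\eta^2w_y^2\,d\mu$. Integration in $y$ gives \eqref{eq:mean}, and the case $\eta=1$ gives \eqref{eq:hersch}.
\end{proof}

Local maps will come from the preimage $\hsi$ of $\si$ in $\Hy$. If $u$ is a compactly supported Lipschitz function on $\hsi$, the formula
$$u_\#(x)=\Big(\sum_{T\in\Gamma}u(Tx)^2\Big)^{1/2}$$
defines a Lipschitz function on $\si$. Denoting lifted measures by the same letter, we have
\begin{equation}\label{eq:push}
\int_\si u_\#^2\,d\mu=\int_{\hsi}u^2\,d\mu,\qquad\int_\si|du_\#|^2\,dA\le\int_{\hsi}|du|^2\,dA.
\end{equation}

\section{A map into a hemisphere of the Hilbert sphere}\label{sec:map}

The inequality in \eqref{eq:push} is strict when two translates of $u$ overlap and their gradients point in different directions. We now measure this gain for a radial function.

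\begin{proposition}\label{prop:W}
There are universal constants $c_0,C_0>0$ such that, for every closed hyperbolic surface $M$ and every $R\ge1$, there is a local map $W=(w_q)_{q\in M}$ of radius $R$ on $M$ with $w_q\ge0$, $|W|\equiv1$, and
\begin{equation}\label{eq:density}
|dW|^2\le\frac14+\frac{C_0}{R^2}-c_0e^{-2\inj}\quad\text{almost everywhere.}
\end{equation}
\end{proposition}

\begin{proof}
Fix a smooth function $\psi\ge0$, supported in $[\frac18,\frac78]$ and equal to $1$ on $[\frac14,\frac34]$. Let $\phi(r)=a_Re^{-r/2}\psi(r/R)$, where $a_R>0$ is determined by $2\pi\int\phi^2\sinh r\,dr=1$. We have
\begin{align*}
2\pi\int\phi'^2\sinh r\,dr&\le\pi a_R^2R\int\Big(\frac{\psi'}R-\frac\psi2\Big)^2=\pi a_R^2R\int\Big(\frac{\psi^2}4+\frac{\psi'^2}{R^2}\Big),\\
1&\ge\pi a_R^2R\,(1-e^{-R/4})\int\psi^2.
\end{align*}
Therefore $I:=2\pi\int\phi'^2\sinh r\,dr\le\frac14+CR^{-2}$.

For $y\in\Hy$ put $\phi_y=\phi(d(\cdot,y))$. For $q\in M$ put $w_q=(\phi_y)_\#$, where $y$ is any lift of $q$. Fix $p\in M$ and a lift $x$ of $p$. Then $\int_Mw_q(p)^2dq=\int_\Hy\phi_y(x)^2dy=1$.

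For $y$ lying over $q$, let $v(y)\in T_x\Hy$ be the lift of $\nabla\log w_q(p)$ if $w_q(p)>0$, and let $v(y)=0$ otherwise. Note that $v(Ty)=v(y)$ for $T\in\Gamma$. Since $w_q^2=\sum\phi_y^2$ and $w_q\nabla w_q=\sum\phi_y\nabla\phi_y$, with sums over the lifts of $q$, we have
$$\sum|\nabla\phi_y|^2-|\nabla w_q|^2=\sum|\nabla\phi_y-\phi_yv(y)|^2.$$
Here we take $\nabla w_q=0$ on $\{w_q=0\}$, as we may almost everywhere. Integrating in $q$,
\begin{equation}\label{eq:gain}
I-|dW|^2(p)=\int_\Hy|\nabla\phi_y(x)-\phi_y(x)v(y)|^2\,dy.
\end{equation}

There is $T\in\Gamma$ whose displacement $s=d(x,Tx)$ satisfies $1\le s\le2\inj(p)+2$. Indeed, take an element of displacement $2\inj(p)$, and its first positive power with displacement at least $1$. If $s>R/8$, then $e^{-2\inj(p)}\le CR^{-2}$, and \eqref{eq:density} follows because \eqref{eq:gain} is nonnegative. So assume $s\le R/8$.

Let $\omega(y)$ be the unit vector at $x$ pointing to $y$. Let $Z$ be the set of $y$ such that
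$$\tfrac38R\le d(x,y)\le\tfrac58R,\qquad\angle\big(\omega(y),\omega(T^{-1}x)\big)\ge\tfrac\pi2,\qquad\angle\big(\omega(y),\omega(Tx)\big)\ge\tfrac{3\pi}8.$$
The admissible directions have measure at least $\pi/4$, so $\int_Z\phi_y(x)^2dy\ge c$.

Let $y\in Z$. The triangle with vertices $x,Tx,Ty$ has an angle of at least $\pi/2$ at $Tx$. Its angle at $x$ is therefore at most the angle of parallelism $\arcsin(1/\cosh s)$, which is less than $\pi/4$. Hence $\angle(\omega(y),\omega(Ty))\ge\pi/8$. Moreover, $d(x,Ty)$ differs from $d(x,y)$ by at most $s$, so both lie in $[R/4,3R/4]$. Thus, at $x$,
$$\nabla\phi_y=\tfrac12\phi_y\,\omega(y),\qquad\nabla\phi_{Ty}=\tfrac12\phi_{Ty}\,\omega(Ty),\qquad\phi_{Ty}^2\ge e^{-s}\phi_y^2.$$
The integral in \eqref{eq:gain} is at least the mean of the integrals over $Z$ and over $TZ$. It follows that
$$I-|dW|^2(p)\ge\frac{e^{-s}}2\int_Z\phi_y^2\Big(\big|\tfrac12\omega(y)-v(y)\big|^2+\big|\tfrac12\omega(Ty)-v(y)\big|^2\Big)dy\ge ce^{-s},$$
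which proves \eqref{eq:density}.
\end{proof}

\section{Eigenvalue bounds and a stability result}\label{sec:bounds}

We prove Theorem A for arbitrary measures without atoms.

\begin{thmA}
If $\gamma\ge\gamma_0$, $\lambda_1(\si,\mu)=\frac14$ and $m=\mu(\si)\ge A/2$, then
$$m+c\left(\|\mu-dA\|_{H^{-1}}^2+\int_Me^{-2\inj}\,dA+|M\setminus\si|\right)\le\left(1+\frac C{\log^2\gamma}\right)A.$$
\end{thmA}

\begin{proof}
Let $R=\frac12\log A$, so that $e^R=\sqrt A$, and let $W$ be the restriction to $\si$ of the map of Proposition \ref{prop:W}. Define $f=|dW|^2$ on $\si$ and $f=0$ on $M\setminus\si$, and put
$$D=\frac14+\frac{C_0}{R^2}-f.$$
For $\gamma_0$ large, $f$ and $D$ take values in $[0,1]$. Also, $D\ge c_0e^{-2\inj}$ on $M$, and $D\ge\frac14$ on $M\setminus\si$. By \eqref{eq:hersch}, there is a universal constant $C_1$ such that
\begin{equation}\label{eq:delta}
Q(W)+\int_MD\,dA+\frac A{R^2}\le\delta:=\frac{A-m}4+\frac{C_1A}{R^2}.
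\end{equation}
The three terms on the left are nonnegative. Hence $\delta\ge1$, and
$$\int_Me^{-2\inj}\,dA+|M\setminus\si|\le C\delta.$$
It remains to show that $\|\mu-dA\|_{H^{-1}}^2\le C\delta$.

Let $\eta\in C^\infty(M)$ satisfy $\|\eta\|_{H^1}=1$. Since $|W|\equiv1$, we have $\int_Mw_q\,dw_q\,dq=0$. Using this, \eqref{eq:mean} and $m\ge A/2$, we obtain for $\gamma_0$ large
$$0\le Q(\eta W)\le\int_\si\big(|d\eta|^2+f\eta^2\big)\,dA-\Big(\frac14-\frac{C\sqrt A}m\Big)\int\eta^2\,d\mu\le1-\frac18\int\eta^2\,d\mu.$$
So $Q(\eta W)\le1$ and $\int\eta^2d\mu\le8$. In the same way,
$$Q(W,\eta W)=\int_M\eta f\,dA-\frac14\int\eta\,d\mu+\frac1{4m}\int_M\Big(\int w_q\,d\mu\Big)\Big(\int\eta w_q\,d\mu\Big)dq.$$
By \eqref{eq:mean}, applied to $1$ and to $\eta$, the absolute value of the last term is at most $C\sqrt{A/m}\le C$. Since $Q$ is nonnegative,
$$|Q(W,\eta W)|\le\sqrt{Q(W)\,Q(\eta W)}\le\sqrt\delta.$$
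Finally, $\|f-\frac14\|_{L^2}^2\le2\int_MD\,dA+2C_0^2AR^{-4}\le C\delta$. Putting these together,
$$\frac14\left|\int\eta\,d\mu-\int_M\eta\,dA\right|\le\sqrt\delta+C+\|f-\tfrac14\|_{L^2}\le C\sqrt\delta.\qedhere$$
\end{proof}

The normalized first eigenvalue equals $m/4$, and the bound on $m$ is trivial when $m<A/2$. Hence, for $\gamma\ge\gamma_0$ and all $\ell\ge1$,
\begin{equation}\label{eq:upper}
\max\big\{\lambda_1^*(\gamma),\,\sigma_1^*(\gamma,\ell)\big\}\le\pi\gamma+C\gamma/\log^2\gamma.
\end{equation}

\section{Coverings with a large first eigenvalue}\label{sec:covers}

A homomorphism from $\Gamma$ to the symmetric group $S_n$ defines a covering $M_n\to M$ of degree $n$. It also defines an orthogonal representation $\pi_n$ of $\Gamma$ on $V_n=\{v\in\R^n:\sum v_i=0\}$. Let $\pi_\infty$ be the regular representation on $\ell^2(\Gamma)$.

\begin{theorem}[Magee-Puder-van Handel \cite{MPH}]\label{thm:strong}
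Let $\Gamma$ be the fundamental group of a closed surface of genus at least two. There are homomorphisms $\Gamma\to S_n$, one for each $n\ge2$, such that $\|\pi_n(z)\|\to\|\pi_\infty(z)\|$ for every $z\in\mathbb C[\Gamma]$.
\end{theorem}

In \cite{MPH} the convergence is proved in probability for uniformly random homomorphisms, and a diagonal argument gives the statement above. The convergence also holds when $z$ is a matrix with entries in $\mathbb C[\Gamma]$. Indeed, the reduced $C^*$-algebra of $\Gamma$ embeds in every ultraproduct of the matrix algebras, and an injective $*$-homomorphism is completely isometric.

We fix such homomorphisms. Let $\si_n\subset M_n$ be the preimage of $\si$, and define
$$\lambda_0(\hsi,\nu)=\inf\Big\{\int_{\hsi}|du|^2\,dA\ :\ u\in H^1(\hsi)\text{ has compact support},\ \int_{\hsi}u^2\,d\nu=1\Big\}.$$

\begin{proposition}\label{prop:cover}
Let $\nu=\mu_g$ for a smooth conformal metric $g$ on $\si$, and suppose that $\lambda_0(\hsi,\nu)>0$. Then $\si_n$ is connected for large $n$, and
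$$\liminf_{n\to\infty}\lambda_1(\si_n,\nu)\ge\min\big\{\lambda_1(\si,\nu),\lambda_0(\hsi,\nu)\big\}.$$
\end{proposition}

\begin{proof}
Write $\lambda_0=\lambda_0(\hsi,\nu)$. The eigenvalue problem on $\si_n$ is the direct sum of the problem on $\si$ and the problem for $\pi_n$-equivariant maps $U:\hsi\to V_n$. Let $s_n$ be the lowest eigenvalue of the latter. It suffices to show that $\liminf s_n\ge\lambda_0$. For a map $U$ which is equivariant under any orthogonal representation, $|U|$ and $|dU|$ are functions on $\si$, and we put
$$P(U)=\int_\si|dU|^2\,dA-\lambda_0\int_\si|U|^2\,d\nu.$$

Suppose that $s_n\le\lambda_0-\kappa$ along a subsequence, with $\kappa>0$. Take eigenmaps $U_n$ with $\int_\si|U_n|^2d\nu=1$, so that $P(U_n)\le-\kappa$. The Poincar\'e inequality for $|U_n|$ on $\si$ bounds $U_n$ in $H^1$. Fix $\zeta\in C_c^\infty(\Hy)$ with $\sum_T\zeta\circ T^{-1}=1$. Local elliptic estimates, summed over the coordinates, give $\|\zeta U_n\|_{H^2(\hsi)}\le C'$, independently of $n$.

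Let $X$ be the space of functions in $H^2(\hsi)$ supported in $\operatorname{supp}\zeta$. Its inclusion in $H^1(\hsi)$ is compact. So, given $\eps\in(0,1)$, there are orthonormal $b_1,\dots,b_N\in X$ such that the orthogonal projection $\Pi$ onto their span satisfies $\|u-\Pi u\|_{H^1}\le\eps\|u\|_{H^2}$ on $X$. For an orthogonal representation $\pi$ and vectors $v=(v_1,\dots,v_N)$, define the equivariant map
$$U_v(x)=\sum_{T\in\Gamma}\sum_{j=1}^Nb_j(T^{-1}x)\,\pi(T)v_j.$$
Since the $b_j$ have compact support, $P(U_v)=\langle\pi(z)v,v\rangle$ for a self-adjoint matrix $z$ over $\R[\Gamma]$ which does not depend on $\pi$.

If $\pi=\pi_\infty$ and $v$ has finite support, the coordinates of $U_v$ are the translates of one compactly supported function. Then $P(U_v)\ge0$ by the definition of $\lambda_0$, and so $\pi_\infty(z)\ge0$. Applying Theorem \ref{thm:strong} to $t-z$, for a large constant $t$, we get $\pi_n(z)\ge-o(1)$.

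Now write $\Pi(\zeta U_n)=\sum b_jv_j$ with $v_j\in V_n$, so that $\sum|v_j|^2\le C'$. We have $U_n=\sum_T\pi_n(T)(\zeta U_n)\circ T^{-1}$, and therefore the $H^1$ norm of $U_n-U_v$ over $\si$ is at most $C'\eps$. Thus $P(U_n)\ge-C'\eps-o(1)$, with $C'$ independent of $\eps$. For small $\eps$ this is a contradiction.
\end{proof}

\begin{remark}\label{rem:bolza}
The Bolza surface has genus two and $\lambda_1>\frac14$, see \cite{Je}, and the bottom of the spectrum of $\Hy$ is $\frac14$. So, as in \cite{MPH}, its coverings are hyperbolic surfaces of every large genus with $\lambda_1\ge\frac14-o(1)$, and their injectivity radii are bounded below. With \eqref{eq:upper}, this gives $\lambda_1^*(\gamma)=\pi\gamma+o(\gamma)$.
\end{remark}

In general $\lambda_0(\hsi,\mu)$ can be much smaller than $\lambda_1(\si,\mu)$. We show next that, in large genus, this is repaired by discarding a small part of the measure.

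\begin{proposition}\label{prop:super}
For $\gamma\ge\gamma_0$ and $\ell\ge1$,
$$\liminf_{n\to\infty}\frac1n\,\sigma_1^*\big(n(\gamma-1)+1,\,n\ell\big)\ge\sigma_1^*(\gamma,\ell)-\frac{C\gamma}{\log^2\gamma}.$$
\end{proposition}

\begin{proof}
Let $\mu=\mu_g$, where $\sigma_1(g)=1$, and let $m$ be its mass. To a finite family of compactly supported Lipschitz functions $u_i$ on $\hsi$ we associate
$$E=\sum_i\int_{\hsi}|du_i|^2\,dA,\qquad f=\sum_i(u_i)_\#^2.$$
The pairs $(E,f)$ form a convex cone $\mathcal C$.

\medskip
\noindent{\bf Claim 1}: There is $\epsilon\le C\gamma/\log^2\gamma$ such that $\int\min\{1,f\}\,d\mu\le E+\epsilon$ for all $(E,f)\in\mathcal C$.
\medskip

Replace $u_i$ by $u_i/\max\{1,\sqrt f\}$. This composes the map $x\mapsto(u_i(Tx))_{i,T}$ with the nearest point projection onto the unit ball of $\ell^2$. It does not increase $E$, and it replaces $f$ by $\min\{1,f\}$. So we may assume $f\le1$.

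Let $R=\frac14\log A$, and fix $\psi\in C_c^\infty(0,1)$ with $\int\psi^2=1$. In the half-plane model $\{(x,t):t>0\}$ define, for $y=(a,b)\in\R^2$,
$$\chi_y(x,t)=\psi\Big(\frac{\log t}R-a\Big)\,\psi\big(xe^{-R(a+2)}-b\big).$$
Integrating first in $b$ and then in $a$, we find
$$\int\chi_y^2\,dy=1,\qquad\int|d\chi_y|^2\,dy\le C(R^{-2}+e^{-2R})\le CR^{-2}.$$
The support of $\chi_y$ is within distance $2R+1$ of a point at height $e^{R(a+2)}$. Hence $W=\big((u_i\chi_y)_\#\big)_{i,y}$ is a local map of radius $2R+1$ with $|W|^2=f$. By \eqref{eq:push},
$$\int_\si|dW|^2\,dA\le\sum_i\int_{\hsi}\Big(|du_i|^2+u_i^2\int|d\chi_y|^2dy\Big)dA\le E+\frac{CA}{R^2}.$$
Now \eqref{eq:hersch} gives $\int f\,d\mu\le E+CAR^{-2}+C\sqrt A$, which proves the claim.

\medskip
\noindent{\bf Claim 2}: There is a measurable $\theta:\pa\si\to[0,1]$ such that $\int\theta\,d\mu\ge m-\epsilon$, and $\int\theta f\,d\mu\le E$ for all $(E,f)\in\mathcal C$.
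\medskip

The functions $0\le\theta\le1$ form a weak-$*$ compact convex subset of $L^\infty(\mu)$. The expression
$$\Psi(\theta;E,f)=\int(1-\theta+\theta f)\,d\mu-E$$
is continuous and affine in $\theta$, and also in $(E,f)$. By Claim 1, $\min_\theta\Psi\le\epsilon$ for each $(E,f)$. The minimax theorem \cite{Si} gives one $\theta$ with $\Psi(\theta;\cdot)\le\epsilon$ on all of $\mathcal C$. Taking $(E,f)=(0,0)$ gives the first assertion. Multiplying $(E,f)$ by a large constant gives the second.

\medskip
We may assume $m>\epsilon$, so that $\theta\not\equiv0$. Choose smooth functions $0<\theta_j\le1$ which converge to $\theta$ in $L^2(\mu)$. Let $u$ be a compactly supported Lipschitz function on $\hsi$, with energy $E$. By \eqref{eq:push}, Claim 2 and the Poincar\'e inequality, $\|u_\#\|_{H^1(\si)}^2\le C'E$. The trace inequality into $L^4$ then gives
$$\int_{\hsi}\theta_ju^2\,d\mu\le\big(1+C'\|\theta_j-\theta\|_{L^2}\big)E.$$
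So $\liminf_j\lambda_0(\hsi,\theta_j\mu)\ge1$. Also $\lambda_1(\si,\theta_j\mu)\ge1$, since $\theta_j\le1$.

The surface $\si_n$ has genus $n(\gamma-1)+1$ and $n\ell$ boundary components. Apply Proposition \ref{prop:cover} to $\nu=\theta_j\mu$ and let $j\to\infty$. The lower limit in the statement is then at least $m-\epsilon$. We conclude by taking the supremum over $g$.
\end{proof}

\section{The shape of the maximizers}\label{sec:shape}

The next lemma turns weak convergence of the conformal factor into smooth convergence. It is essential that the dimension of the sphere plays no role.

\begin{lemma}\label{lem:smooth}
Let $\Phi_j:B_{r+2}\subset\Hy\to\Sp^{n_j}$ be smooth harmonic maps such that $\rho_j:=4|d\Phi_j|^2\to1$ in the sense of distributions. Then $\Phi_j$ is bounded in $C^k(\overline{B_r})$ and $\rho_j\to1$ in $C^k(\overline{B_r})$, for every $k$.
\end{lemma}

\begin{proof}
By the Bochner formula, $f_j=|d\Phi_j|^2$ satisfies $\frac12\Delta f_j\ge-f_j-f_j^2$. Schoen's small energy estimate \cite[Theorem 2.2]{Sc} uses only this inequality. It gives universal constants $\eps_0,s_0,C$ such that, for $s\le s_0$,
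$$\int_{B_s(x)}f_j\,dA\le\eps_0\quad\Longrightarrow\quad\sup_{B_{s/2}(x)}f_j\le Cs^{-2}.$$
The nonnegative measures $f_j\,dA$ converge weakly to $\frac14dA$. So the hypothesis holds for a fixed small $s$ and all large $j$, on finitely many balls whose halves cover $B_{r+1}$. Hence $f_j$ is bounded on $B_{r+1}$.

We now use the equation $\Delta\Phi_j=-|d\Phi_j|^2\Phi_j$ on successively smaller balls. The right side is bounded, so $\Phi_j$ is bounded in $H^2$. Then the right side is bounded in $H^1$, so $\Phi_j$ is bounded in $H^3$. For $k\ge2$ the space $H^k$ is an algebra, so a bound in $H^{k+1}$ gives one in $H^{k+2}$. The constants do not depend on $n_j$, because the linear estimates are summed over the coordinates, and $\|\sum_iu_iv_i\|_{H^k}\le C_k\sum_i\|u_i\|_{H^k}\|v_i\|_{H^k}$. Thus $\Phi_j$ and $\rho_j$ are bounded in every $C^k(\overline{B_r})$, and the Arzel\`a-Ascoli theorem finishes the proof.
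\end{proof}

\begin{proof}[Proof of Theorem B]
We drop the index $\gamma$. The metric $8g=\rho h$ has first eigenvalue $\frac14$. By Remark \ref{rem:bolza}, its area is $4\lambda_1^*(\gamma)=(1+o(1))A$. The map $\Phi$ is harmonic for $h$, and $\rho=4|d\Phi|_h^2$. Let $v$ solve $v-\Delta_hv=\rho-1$, so that $\|v\|_{H^1}=\|\rho\,dA-dA\|_{H^{-1}}$. Theorem A gives
\begin{equation}\label{eq:small}
\int_M\big(v^2+|dv|^2+e^{-2\inj}\big)\,dA=o(A).
\end{equation}

(i) Fix $r,\eps,k$, and put $J(p)=\int_{B_{r+2}(p)}(v^2+|dv|^2)\,dA$. By Lemma \ref{lem:smooth}, there is $\eps'>0$, depending only on $r,\eps,k$, such that
$$\inj(p)>r+2\ \text{ and }\ J(p)<\eps'\quad\Longrightarrow\quad\|\rho-1\|_{C^k(B_r(p))}<\eps.$$
Indeed, along a sequence of counterexamples with $J\to0$, the functions $\rho=1+v-\Delta v$ would converge to $1$ in distributions on $B_{r+2}$.

By Fubini's theorem and \eqref{eq:small}, $\int_MJ\,dA\le Ce^r\|v\|_{H^1}^2=o(A)$. So the set where $J\ge\eps'$ has area $o(A)$. By \eqref{eq:small}, so does the set where $\inj\le r+2$. This proves (i) for the area of $h$. On the set in (i) we have $\rho>1-\eps$, so it carries a proportion at least $1-\eps-o(1)$ of the area of $g$. This set shrinks when $\eps$ decreases, so the proportion tends to $1$.

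(ii) Let $b$ be the total branching order. The Gauss equation gives $K\le1$, and the Gauss-Bonnet formula gives $\int_MK\,dA_g=2\pi b-A$. Fix $\eps\in(0,1)$ and let $G=\{|K+8|<\eps\}$. Since
$$K=-8\rho^{-1}\big(1+\tfrac12\Delta_h\log\rho\big),$$
part (i) shows that $|M\setminus G|_g=o(A)$ and $|G|_g=A/8+o(A)$. Therefore
$$2\pi b+\int_{M\setminus G}(1-K)\,dA_g=|M\setminus G|_g+A+\int_GK\,dA_g\le\eps A+o(A).$$
Both terms on the left are nonnegative, and $|K+8|\le9+(1-K)$. As $\eps$ is arbitrary, (ii) follows.

(iii) Suppose that $n_\gamma\le n$ along a subsequence. By (i), there are embedded hyperbolic balls of radius $3$ on which $\rho_\gamma\to1$ uniformly. By Lemma \ref{lem:smooth}, a further subsequence of the $\Phi_\gamma$ converges smoothly on $B_1$. The limit is a minimal immersion of a disk into $\Sp^n$ with constant curvature $-8$. Bryant \cite[Theorem 2.3]{Br} proved that $\Sp^n$ contains no minimal surface of constant negative curvature, even locally, so this is a contradiction. The statement on the multiplicity follows by taking $\Phi_\gamma$ linearly full.
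\end{proof}

\begin{remark}
Maximality was used only through the relation $|M_\gamma|_{g_\gamma}/\gamma\to\pi/2$. Hence, for each $n$ there is $c_n>0$ such that every branched minimal surface in $\Sp^n$ of sufficiently large genus $\gamma$, immersed by first eigenfunctions, has area at most $(\frac\pi2-c_n)\gamma$.
\end{remark}

\section{The Steklov problem in large genus}\label{sec:steklov}

We first prove the two estimates in Theorem C. The upper bound holds because a measure carried by few small circles is far from the area measure.

\begin{proposition}\label{prop:up}
If $\gamma_j\to\infty$ and $\ell_j/\gamma_j\to\beta<\infty$, then
$$\limsup_{j\to\infty}\frac{\sigma_1^*(\gamma_j,\ell_j)}{\gamma_j}\le\pi-c\,\frac{\log(2+\beta)}{1+\beta}.$$
\end{proposition}

\begin{proof}
Suppose that the upper limit exceeds $(1-\tau)\pi$, with $\tau>0$. We must bound $\tau$ from below, and we may assume that it is less than a small universal constant. For infinitely many $j$ there is a metric with $\sigma_1=\frac14$ and boundary length $m\ge(1-\tau)A$. We drop the index $j$. By Theorem A, for large $j$,
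\begin{equation}\label{eq:t}
|M\setminus\si|+\|\mu-dA\|_{H^{-1}}^2\le tA,\qquad t:=C\tau.
\end{equation}

Put $N=A+\ell$, $\varrho^2=\kappa A/N$ and $r=t^{1/4}\varrho$, where $\kappa$ is a small universal constant. Let $D_i$ be the removed disks, with centers $p_i$ and radii $r_i$. For each $i$ we choose a function $0\le\eta_i\le1$ of the distance to $p_i$, equal to $1$ on $\overline{D_i}$.
\begin{itemize}
\item If $r_i\le r$, let $\eta_i$ be the logarithmic cutoff between the radii $r$ and $\varrho$. Its energy is at most $C/\log(1/t)$, and its support has area at most $C\varrho^2$.
\item If $r_i>r$, let $\eta_i$ be the linear cutoff between the radii $r_i$ and $r_i+\min\{r_i,1\}$. Its energy is at most $C|D_i|/r^2$, and its support has area at most $C|D_i|$.
\end{itemize}
Let $\eta=\max_i\eta_i$. Its support has area at most $C(\kappa+t)A\le A/4$, and
$$\int_M|d\eta|^2\,dA\le\frac{C\ell}{\log(1/t)}+\frac{CtA}{r^2}\le\frac{CN}{\log(1/t)}.$$
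Since $\eta=1$ on $\pa\si$, we have $\int\eta\,d\mu-\int_M\eta\,dA\ge A/4$. So \eqref{eq:t} gives
$$\frac{A^2}{16}\le tA\Big(A+\frac{CN}{\log(1/t)}\Big).$$
As $t$ is small and $N\le2(1+\beta)A$ for large $j$, we obtain $\log(1/t)\le C(1+\beta)t$. If $t\le(2+\beta)^{-1/2}$, this yields $t\ge c\log(2+\beta)/(1+\beta)$. If $t>(2+\beta)^{-1/2}$, the same inequality is immediate.
\end{proof}

For the lower bound we perforate the surfaces of Remark \ref{rem:bolza}. The construction is in the spirit of \cite{GL,KS}, but the estimates must be uniform in the genus.

\begin{proposition}\label{prop:low}
For all sufficiently large $\beta$,
$$\liminf_{\gamma\to\infty}\frac{\sigma_1^*(\gamma,\lceil\beta\gamma\rceil)}\gamma\ge\pi-C\,\frac{\log\beta}\beta.$$
\end{proposition}

\begin{proof}
Let $M$ be one of the surfaces of Remark \ref{rem:bolza}, with first eigenvalue $\lambda\ge\frac15$, and put $\varrho^2=4/\beta$. Let $V_i$ be the Voronoi cells of a maximal $2\varrho$-separated set. Each cell is convex, contains a ball of radius $\varrho$, and lies in a ball of radius $2\varrho$. There are at most $A/(\pi\varrho^2)\le\beta\gamma$ cells. After scaling by $\varrho^{-1}$, they satisfy the Poincar\'e and Sobolev inequalities with uniform constants.

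Let $p_i\in V_i$ be the center of mass of $V_i$, so that the normal coordinates at $p_i$ have mean zero on $V_i$. Then $B_{c_1\varrho}(p_i)\subset V_i$ for a universal $c_1>0$. Indeed, if $s=d(p_i,\pa V_i)\le\varrho/10$, one of the normal coordinates is at most $2s$ on $V_i$ and at most $-\varrho/2$ on a fixed proportion of $V_i$. This forces $s\ge c\varrho$.

Let $\si$ be the complement of the disks $B_{\varrho^2}(p_i)$. Let $\mu_i$ be the uniform probability measure on $\pa B_{\varrho^2}(p_i)$, and put $\mu=\sum|V_i|\mu_i$, which has mass $A$. Take a smooth function $u$ on $\si$ with $\int u\,d\mu=0$ and energy $E$. Put $a_i=\int u\,d\mu_i$ and $f=\sum a_i1_{V_i}$, so that $\int_Mf\,dA=0$.

The annulus $B_{c_1\varrho}(p_i)\setminus B_{\varrho^2}(p_i)$ is conformal to $\Sp^1\times[0,L]$, with $e^{-L}\le C\varrho$. On this cylinder, a Fourier mode of order $k\ge1$ with amplitude $\alpha$ at one end has energy at least $\pi k\tanh(kL)\alpha^2$. The harmonic extension of the same boundary values to a disk has energy $\pi k\alpha^2$. Using this at the inner circles, we get
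\begin{equation}\label{eq:osc}
\int u^2\,d\mu=\|f\|_{L^2}^2+\sum|V_i|\int(u-a_i)^2\,d\mu_i\le\|f\|_{L^2}^2+C\varrho^2E.
\end{equation}
Next we modify $u$ in each $B_{c_1\varrho}(p_i)$. We keep its radial part, extended to the hole by the constant $a_i$, and we replace its nonradial part by the harmonic extension from the outer circle. This gives $\tilde u\in H^1(M)$ with
\begin{equation}\label{eq:ext}
\int\tilde u\,d\mu_i=a_i,\qquad\int_M|d\tilde u|^2\,dA\le(\coth L)E\le(1+C\varrho^2)E.
\end{equation}

Consider the functionals $\xi_i(v)=\int v\,d\mu_i-|V_i|^{-1}\int_{V_i}v\,dA$. They satisfy
$$\xi_i(v)^2\le C\log(1/\varrho)\int_{V_i}|dv|^2\,dA,\qquad\xi_i(v)^2\le C\varrho^2\int_{V_i}\big(|\nabla^2v|^2+|dv|^2\big)\,dA.$$
For the first inequality, compare the means of $v$ on the two boundary circles of the annulus, and use the Poincar\'e and trace inequalities for the outer one. The second follows from the embedding $H^2\subset C^0$, because $\xi_i$ vanishes on functions which are affine in the normal coordinates at $p_i$. Hence $\xi=\sum a_i|V_i|\xi_i$ satisfies, with $L^2(M)$ norms,
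$$|\xi(v)|\le C\varrho\sqrt{\log(1/\varrho)}\,\|f\|\,\|dv\|,\qquad|\xi(v)|\le C\varrho^2\|f\|\big(\|\nabla^2v\|+\|dv\|\big).$$

Solve $-\Delta v=f$ and $-\Delta z=\xi$ on $M$. Then $\|dv\|^2\le\lambda^{-1}\|f\|^2$, and $\|\nabla^2v\|^2=\|f\|^2+\|dv\|^2$ by the Bochner formula. Therefore
$$\|d(v+z)\|^2=\|dv\|^2+2\xi(v)+\|dz\|^2\le\big(\lambda^{-1}+C\varrho^2\log(1/\varrho)\big)\|f\|^2.$$
On the other hand, by \eqref{eq:ext},
$$\|f\|^2=\sum a_i|V_i|\int\tilde u\,d\mu_i=\int_M\langle d(v+z),d\tilde u\rangle\,dA.$$
The Cauchy-Schwarz inequality, \eqref{eq:ext} and \eqref{eq:osc} now give
$$\int u^2\,d\mu\le\big(\lambda^{-1}+C\varrho^2\log(1/\varrho)\big)E.$$
Since $\lambda^{-1}\le4+o(1)$, we obtain $\lambda_1(\si,\mu)A\ge(\pi-C\beta^{-1}\log\beta-o(1))\gamma$. Lemma \ref{lem:mono} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem C]
For $\beta\in[0,\infty]$, let $\underline F(\beta)$ and $\overline F(\beta)$ be the least and the greatest limit points of $\sigma_1^*(\gamma_j,\ell_j)/\gamma_j$, over all sequences with $\gamma_j\to\infty$ and $\ell_j/\gamma_j\to\beta$. By \eqref{eq:upper}, they lie in $[0,\pi]$.

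Fix $\gamma'\ge\gamma_0$ and $\ell'\ge1$, and put $b=\ell'/(\gamma'-1)$. Given a sequence as above and $0<t<\min\{1,(1+\beta)/(1+b)\}$, let $n_j=\lfloor t\gamma_j/(\gamma'-1)\rfloor$. For large $j$,
$$n_j(\gamma'-1)+1\le\gamma_j,\qquad n_j(\gamma'-1)+1+n_j\ell'\le\gamma_j+\ell_j.$$
So Lemma \ref{lem:mono} and Proposition \ref{prop:super} give
$$\underline F(\beta)\ge\min\Big\{1,\frac{1+\beta}{1+b}\Big\}\left(\frac{\sigma_1^*(\gamma',\ell')}{\gamma'-1}-\frac C{\log^2\gamma'}\right).$$
Letting $\gamma'\to\infty$ with $b\to\beta'<\infty$, we conclude that
\begin{equation}\label{eq:compare}
\underline F(\beta)\ge\min\Big\{1,\frac{1+\beta}{1+\beta'}\Big\}\,\overline F(\beta').
\end{equation}

Taking $\beta'=\beta$ shows that $\underline F=\overline F=:F$ on $[0,\infty)$. By \eqref{eq:compare}, $F$ is nondecreasing and $F(\beta)/(1+\beta)$ is nonincreasing, so $F$ is continuous. Propositions \ref{prop:up} and \ref{prop:low} give the two bounds on $\pi-F$; for bounded $\beta$ the upper one is trivial. In particular, $F<\pi$ and $F(\beta)\to\pi$ as $\beta\to\infty$. Also, $F(0)\ge F(\beta)/(1+\beta)>0$ for large $\beta$.

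Finally, \eqref{eq:compare} with $\beta=\infty$ gives $\underline F(\infty)=\overline F(\infty)=\pi$. Hence $F$ extends continuously to $[0,\infty]$, and
$$\frac{\sigma_1^*(\gamma_j,\ell_j)}{\gamma_j}-F\Big(\frac{\ell_j}{\gamma_j}\Big)\to0$$
whenever $\gamma_j\to\infty$ and $\ell_j/\gamma_j$ converges in $[0,\infty]$. Since $[0,\infty]$ is compact, the convergence is uniform in $\ell$.
\end{proof}

\end{document}
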